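\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\LL}{\mathbb L}
\newcommand{\ra}{\rightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prym}{Prym}
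\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Prym-Tyurin varieties of large dimension and root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Hodge general Prym-Tyurin variety of fixed exponent and large dimension, defined by a correspondence with a bounded number of fixed points, is a Jacobian, a classical Prym variety or, up to an isogeny of bounded degree, the Prym variety of a root system of type $A$, $D$ or $E$. The first step is to show that a curve of $m$ times the minimal class on a Hodge general principally polarized abelian variety of dimension $g$ has genus at most $mg+(m-1)^2$. This proves a conjecture of Jow, Sauvaget and Zelaci for these varieties.
\end{abstract}

\maketitle

\section{Introduction}

An involution without fixed points on a smooth complex curve gives rise to a principally polarized abelian variety (ppav), its Prym variety. Kanev showed that the involution can be replaced by a correspondence without fixed points which satisfies a quadratic equation on the Jacobian (\cite{k1}). He then constructed such correspondences from the root systems $A_r$, $D_r$, $E_6$ and $E_7$ (\cite{k2}). Further examples have been obtained from finite groups (\cite{lr}, \cite{clrr}), and Ortega found one of a different nature on the Brill-Noether curve of a general curve of odd genus (\cite{o}). The main result of this paper is a converse to Kanev's construction when the dimension is large compared with the exponent.
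\vspace{.2cm}

A ppav $(P,\Xi)$ is a \emph{Prym-Tyurin variety of exponent $e$} for a smooth connected projective curve $X$ if $P\subset JX$ and the theta divisor of $JX$ restricts to the class $e\Xi$. Let $N\in\End(JX)$ be the norm-endomorphism of $P$, that is, $e$ times the orthogonal projector onto $P$. We say that $P$ is \emph{defined by a correspondence with $t$ fixed points} if $\gamma=1-N$ is induced by an effective symmetric divisor $D\subset X\times X$ which does not contain the diagonal $\Delta$ and has $D\cdot\Delta=t$. Kanev's criterion is the case $t=0$: if such a divisor misses $\Delta$ and its endomorphism satisfies $(\gamma-1)(\gamma+e-1)=0$, then $\im(1-\gamma)$ is a Prym-Tyurin variety of exponent $e$. The exponents $1$ and $2$ are classified by the theorems of Matsusaka and Welters (\cite{w}). To our knowledge no structure theorem was available for any $e\geq 3$.
\vspace{.2cm}

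Let $R$ be an irreducible root system of type $A$, $D$ or $E$, with roots of norm $2$. Let $Y$ be a smooth projective curve and $j:Y\setminus B\hookrightarrow Y$ the complement of a finite set. A homomorphism $\pi_1(Y\setminus B)\ra\Aut(R)$ makes the weight lattice of $R$ into a local system $\MM$. The space $H^1(Y,j_*\MM_\QQ)$ is a Hodge structure of weight one, polarized by the intersection form. The image of
$$
H_1(Y\setminus B,\MM)=H^1_c(Y\setminus B,\MM)
$$
is a lattice in this space, and we denote the corresponding abelian variety by $\Prym(Y,R)$. Kanev's examples arise from $Y=\PP^1$ with reflections as local monodromies.

We call $(P,\Xi)$ \emph{Hodge general} if $\End(P)=\ZZ$ and the Hodge classes in $H^4(P,\ZZ)$ are the multiples of $[\Xi]^2/2$. This holds whenever the Hodge group is the full symplectic group, for instance for a very general Jacobian or Prym variety.

\begin{thm}\label{main}
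For all $e\geq1$ and $t\geq0$ there is a constant $c=c(e,t)$ with the following property. Let $(P,\Xi)$ be a Hodge general Prym-Tyurin variety of exponent $e$ and dimension $g>c$, defined by a correspondence with $t$ fixed points. Then one of the following holds.
\begin{itemize}
\item[(i)] $(P,\Xi)$ is the Jacobian of a smooth curve.
\item[(ii)] $(P,\Xi)$ is the Prym variety of a double covering of smooth curves with at most two branch points.
\item[(iii)] There is an isogeny $P\ra\Prym(Y,R)$ of degree at most $c$ which pulls back the intersection form to $\Xi$. Here $R$ is irreducible of type $A$, $D$ or $E$, the rank of $R$ and the genus of $Y$ are at most $c$, and all but at most $c$ of the local monodromies lie in the Weyl group $W(R)$.
\end{itemize}
\end{thm}

The hypotheses mention no covering and no group, and they put no bound on the degree of the correspondence or on the genus of $X$. Jacobians and classical Prym varieties depend on about $3g$ parameters. All the other families are much smaller.

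\begin{cor}\label{moduli}
Fix $e$ and $t$. The Hodge general Prym-Tyurin varieties of dimension $g$ and exponent $e$, defined by a correspondence with $t$ fixed points and not of type {\rm(i)} or {\rm(ii)}, lie in a subvariety of $\cA_g$ of dimension at most $2g+c'(e,t)$.
\end{cor}

The proof starts from a problem in Castelnuovo theory. The curve $X$ maps to $P$ with class $e$ times the minimal class $[\Xi]^{g-1}/(g-1)!$. The general bounds for the genus of a curve in an abelian variety, due to Debarre (\cite{d}) and Pareschi and Popa (\cite{pp}), are quadratic in the degree. Jow, Sauvaget and Zelaci conjectured that a curve of $m$ times the minimal class has genus at most $mg+p(m)$ for a polynomial $p$ (\cite{jsz}, see also \cite[\S5]{d}). Welters treated $m=2$. Macr\`i and Schmidt obtained strong bounds on threefolds of Picard number one (\cite{ms}), and Alvarado recently proved the bound $2mg-1$ for smooth hyperelliptic curves (\cite{a}).

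\begin{thm}\label{genus}
Let $(A,\Theta)$ be a Hodge general ppav of dimension $g\geq2$. An irreducible curve in $A$ whose class is $m$ times the minimal class has geometric genus at most
$$
mg+(m-1)^2 .
$$
\end{thm}

Equality holds for Abel-Jacobi curves, for Abel-Prym curves and for smooth curves on abelian surfaces. Like \cite{ms}, we use the tilt stability of \cite{bmt}, but we apply it to the Fourier-Mukai transform of a line bundle on the curve. We show that this transform is stable for the limiting slope called the Brill-Noether slope in \cite{li}. This is an analogue of the stability of Picard bundles (\cite{ke}, \cite{el}), and we prove it by letting the function field of the curve act on destabilizing subobjects. Theorem \ref{genus} then yields a correspondence of bounded degree. Its root system is constructed much as for graphs with least eigenvalue $-2$ (\cite{cgss}).
\vspace{.2cm}

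Every ppav is a Prym-Tyurin variety of some exponent (\cite[Corollary 12.2.4]{bl}). The least exponent for a very general ppav is $6$ in dimension $6$ (\cite{adfio}, \cite{egs}) and grows at least exponentially with the dimension (\cite{es}). Our classification concerns the opposite range. It does not determine this least exponent, nor does it decide whether every ppav is defined by a correspondence without fixed points (see \cite{i}).

\section{The Fourier-Mukai transform of a curve}

Let $(A,\Theta)$ be a Hodge general ppav of dimension $g\geq2$, with $\Theta$ symmetric of class $\theta$. Let $C$ be a smooth curve of genus $h$ and $f:C\ra A$ a morphism which is birational onto its image, with $f_*[C]=m\,\theta^{g-1}/(g-1)!$. By the hypothesis on $A$, every $F\in D^b(A)$ has
$$
\ch(F)=r+d\,\theta+s\,\frac{\theta^2}{2}+\cdots
$$
with \emph{integers} $r=r(F)$, $d=d(F)$, $s=s(F)$. The slope of a sheaf is $d/r$, and torsion sheaves have slope $+\infty$. We write $\cP_a\in\Pic^0(A)$ for the line bundle attached to $a\in A$.

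Let $\cB\subset D^b(A)$ be the abelian category of complexes $F$ with cohomology in degrees $-1$ and $0$, such that the Harder-Narasimhan slopes of $\cH^{-1}(F)$ are $\leq0$ and those of $\cH^0(F)$ are $>0$. We call $F\in\cB$ \emph{null} if $d(F)=s(F)=0$. We shall use the following known facts.

\begin{lem}\label{tilt}
{\rm(a)} One has $d\geq0$ on $\cB$. If $d(F)=0$, then $\cH^{-1}(F)$ is zero or semistable of slope $0$, the sheaf $\cH^0(F)$ is supported in codimension $\geq2$, and $r(F)\leq0\leq s(F)$.

{\rm(b)} Subobjects and quotients of null objects are null. A null object is an iterated extension of objects $\cP_a[1]$ and of sheaves supported in codimension $\geq3$.

{\rm(c)} For $\alpha>0$ set $\nu_\alpha=(s-\alpha r)/d$, with value $+\infty$ if $d=0$. Objects of $\cB$ have Harder-Narasimhan filtrations for $\nu_\alpha$, and the semistable ones satisfy $d^2\geq rs$.
\end{lem}

\begin{proof}
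Part (a) follows from the definition and Bogomolov's inequality, and it gives the first assertion of (b). If $F$ is null, then $\cH^0(F)$ is supported in codimension $\geq3$. Moreover $\cH^{-1}(F)$ differs from its reflexive hull only in codimension $\geq3$, and this hull is semistable with $\ch_1=\ch_2=0$. By \cite[Theorem 2]{si} such a reflexive sheaf is an iterated extension of stable flat bundles, and on $A$ these are the $\cP_a$. Part (c) is due to \cite{bmt} and \cite{bms}; see \cite[\S2]{blms} for the statement in any dimension.
\end{proof}

Let $\Phi$ be the Fourier-Mukai autoequivalence of $D^b(A)$ (\cite{muk}). It satisfies $\Phi(\CC_a)=\cP_a$ and $\Phi(\cO(-\Theta))=\cO(\Theta)[-g]$, and for a line bundle $L$ on $C$ one has $\ch\Phi(f_*L)=\chi(L)-m\theta$. For each divisor $Z$ on $C$ of degree $>2h-2$ we obtain a vector bundle
$$
V_Z:=\Phi(f_*\cO_C(Z)).
$$
Evaluation at sufficiently many points of $C$ embeds $V_Z$ in a direct sum of bundles $\cP_a$. Hence $E_Z:=V_Z[1]$ is an object of $\cB$, with $d=m$ and $s=0$. For $Z\leq Z'$ we have $E_Z\subset E_{Z'}$ in $\cB$, with null quotient.

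Let $E$ be the direct system of the $E_Z$. By a subobject of $E$ we mean a subobject of some $E_Z$, and we set $\Ext^i(F,E):=\varinjlim\Ext^i(F,E_Z)$. The union of the sheaves $\cO_C(Z)$ is the constant sheaf $K:=\CC(C)$. Therefore the field $K$ acts on $E$, and the $\Ext^i(F,E)$ are $K$-vector spaces.

\begin{lem}\label{hom}
{\rm(a)} If $F\in\cB$ has $d(F)=0$, then $\Hom(F,E_Z)=0$.

{\rm(b)} If $F$ is null, then $\Ext^1(F,E)=0$.

{\rm(c)} $\Hom(E_Z,E)$ has dimension one over $K$.
\end{lem}

\begin{proof}
If a sheaf $T$ is supported in codimension $\geq k$, then $\Ext^i(T,V_Z)=0$ for $i<k$. For (a) it remains to exclude a non-zero map to $V_Z$ from a semistable sheaf of slope $0$. Since $V_Z\subset\bigoplus\cP_a$, the image of such a map would contain a stable sheaf of slope $0$, whose reflexive hull is some $\cP_a$. But $\Hom(\cP_a,V_Z)=\Hom(\CC_a,f_*\cO_C(Z))=0$.

For (b) it remains to treat $F=\cP_a[1]$. In this case $\Ext^1(F,E)=\Ext^1(\CC_a,f_*K)$. This group vanishes, because a general local function vanishing at $a$ acts invertibly on $f_*K$. Finally, $\Hom(E_Z,E)=\Hom(f_*\cO_C(Z),f_*K)=K$, since $f$ is birational onto its image.
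\end{proof}

\begin{thm}\label{stable}
Every non-zero subobject $F\subset E$ with $d(F)<m$ has $s(F)<0$.
\end{thm}

\begin{proof}
By Lemma \ref{hom}(a), non-zero subobjects of $E$ have $1\leq d\leq m$. We first check that $s$ is bounded above on them. Fix $Z_0$. Replacing $F$ by $F\cap E_{Z_0}$ changes neither $d$ nor $s$, so assume $F\subset E_{Z_0}$. The maximal $\nu_1$-slope $\nu^+$ of $E_{Z_0}$ is finite, and it bounds the slopes of the Harder-Narasimhan factors of $F$. A factor with $r\leq0$ has $s\leq s-r\leq\nu^+d$. A factor with $r>0$ has $s\leq d^2/r\leq md$. This gives the bound.

Thus $s/d$ has a maximum $\sigma\geq0$ on the non-zero subobjects of $E$. Call a subobject \emph{extremal} if $s=\sigma d$. By additivity, sums and intersections of extremal subobjects are extremal. Choose a non-zero extremal $S$ with $d(S)$ minimal. We must show that $\sigma=0$ and $d(S)=m$. Let $\mathcal S$ be the set of finite sums of translates $\varphi S$, with $\varphi\in K^*$. Its members are extremal.
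\vspace{.2cm}

\emph{Claim. Some $F\in\mathcal S$ has $d(F)=m$.} We shall use twice that $K$ cannot act on a non-zero coherent sheaf on $A$, whose endomorphism algebra is finite-dimensional over $\CC$.

Suppose first that all members of $\mathcal S$ are sheaves. Among those with maximal $d$ choose $F_0$ of minimal rank. For $F_0\subset F\in\mathcal S$ the quotient $F/F_0$ is null of rank $0$, so it is a sheaf supported in codimension $\geq3$. Hence
$$
\cE xt^i(F,\cO_A)\ra\cE xt^i(F_0,\cO_A)
$$
is an isomorphism for $i=0,1$. Every $\varphi\in K$ maps $F_0$ into such an $F$, so $K$ acts on the sheaves $\cE xt^i(F_0,\cO_A)$, $i=0,1$. One of them is non-zero because $d(F_0)>0$, a contradiction.

Therefore $\cH^{-1}(F)\neq0$ for some $F\in\mathcal S$. Let $k=\CC(A)$, let $V$ be the union of the generic stalks of the $V_Z$, and let $0\neq U\subset V$ be the union of the generic stalks of the $\cH^{-1}(F)$, $F\in\mathcal S$. The space $V$ consists of the sections of the Poincar\'e bundle over $\operatorname{Spec}(K\otimes_\CC k)$. So it is an invertible module over $K\otimes_\CC k$, and $U$ is a submodule. This ring is a localization of the coordinate ring of an integral affine curve over $k$. It follows that $V/U$ is finite-dimensional over $k$.

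Let $W_Z$ be the image of $V_Z$ in the constant sheaf $V/U$. Given $Z$, choose $F\in\mathcal S$ such that the generic stalk of $\cH^{-1}(F)$ contains $U\cap(V_Z\otimes k)$, and choose $Z'\geq Z$ with $F\subset E_{Z'}$. The quotient $E_{Z'}/F$ has the form $Q[1]$, where $Q$ is a torsion-free sheaf with slopes $\leq0$. The kernel of $V_{Z'}\ra Q$ is $\cH^{-1}(F)$, so the image of $V_Z$ in $Q$ is $W_Z$. Hence $d(W_Z)\leq0$. The $W_Z$ increase with $Z$ and have bounded rank and degree, so their reflexive hulls stabilize. The limit is a coherent sheaf on which $K$ acts, so it is zero. Thus $V_Z\ra Q$ vanishes, which means $E_Z\subset F$. The claim follows.
\vspace{.2cm}

For $F$ as in the claim, Lemma \ref{tilt}(a) applied to $E_{Z'}/F$ gives $s(F)\leq0$. Hence $\sigma=0$. Now take a direct sum $F=\varphi_1S\oplus\cdots\oplus\varphi_jS\subset E$ with $j$ maximal. For every $\varphi\in K^*$ the subobject $\varphi S\cap F$ is non-zero and extremal, so $d(\varphi S\cap F)=d(\varphi S)$ by minimality. Adding translates of $S$ to $F$ therefore does not increase $d$, and $d(F)=m$ by the claim. If $F\subset E_Z$, the quotient is null. By Lemma \ref{hom},
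$$
K\simeq\Hom(E_Z,E)\simeq\Hom(F,E)\simeq\Hom(S,E)^{\oplus j}
$$
as $K$-vector spaces. Hence $j=1$ and $d(S)=m$.
\end{proof}

\section{The genus of the curve and the degree of the correspondence}

\begin{proof}[Proof of Theorem \ref{genus}]
Let $C$ be the normalization of the curve, with notation as in \S2. We may assume that $n:=h-mg$ is positive. Set
$$
L:=\omega_C\otimes f^*\cO(-\Theta),\qquad F:=\Phi(f_*L)[1].
$$
Since $\chi(L)=n-1$, the object $F$ has $(r,d,s)=(1-n,m,0)$.

Write $L=\cO_C(Z_0)$ and choose $Z$ of large degree with $Z-Z_0$ effective and reduced. We get a triangle $F\ra E_Z\ra H[1]$, where $H$ is a direct sum of bundles $\cP_a$. The sheaf $\cH^0(F)$ is a quotient of $H$, so its slopes are $\geq0$. A stable quotient of slope $0$ would have some $\cP_a$ as its reflexive hull, whereas $\Hom(F,\cP_a)=\Hom(f_*L[1],\CC_a)=0$. Hence $F$ lies in $\cB$ and is a subobject of $E$.

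By Serre duality, $\Hom(f_*L,\cO(-\Theta)[g-1])=H^1(C,\omega_C)^*\neq0$. Applying $\Phi$ we obtain a non-zero morphism $F\ra\cO(\Theta)$. Let $I$ be its image and $F'$ its kernel in $\cB$. Then $I$ is a sheaf of positive rank, so $d(I)\geq1$. Lemma \ref{tilt}(a), applied to $\cO(\Theta)/I$, gives $d(I)=1$ and $s(I)\leq1$. Therefore
$$
r(F')\leq-n,\qquad d(F')=m-1,\qquad s(F')\geq-1 .
$$
In particular $F'\neq0$, so $m\geq2$, and $\nu_{1/n}(F')\geq0$. Let $(r,d,s)$ be the invariants of the first step of the Harder-Narasimhan filtration of $F'$ for $\nu_{1/n}$. We have $0<d\leq m-1$ and $r\leq ns$, and $s\leq-1$ by Theorem \ref{stable}. Hence
$$
(m-1)^2\geq d^2\geq rs\geq ns^2\geq n . \qedhere
$$
\end{proof}

Now let $(P,\Xi)$ be a Prym-Tyurin variety of exponent $e$ for $X$, with $\Xi$ symmetric. The Abel-Prym map $X\ra P$ factors as
$$
X\stackrel{\rho}{\longrightarrow}C\stackrel{f}{\longrightarrow}P,
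$$
where $C$ is the normalization of the image. Let $k=\deg\rho$ and let $h$ be the genus of $C$. The curve $C$ has $m=e/k$ times the minimal class, and $f^*:P\ra JC$ is injective because $\rho^*f^*$ is. By Welters' criterion (\cite[Theorem 12.2.2]{bl}), $P$ is a Prym-Tyurin variety of exponent $m$ for $C$.

\begin{prop}\label{reduce}
Suppose that $P$ is Hodge general of dimension $g\geq2$, and defined by a correspondence on $X$ with $t$ fixed points. Then $P\subset JC$ is defined by a correspondence without fibre components, of degree at most $(e-1)^2+t/2$ and with at most $2(e-1)^2+2t$ fixed points.
\end{prop}

\begin{proof}
Let $D$ be the correspondence on $X$. Let $\mathcal N$ be the pull-back of $\cO(\Xi)$ to $C\times C$ under $(x,y)\mapsto f(x)-f(y)$, and let $\mathcal N_X$ be its pull-back to $X\times X$. These bundles induce the norm-endomorphisms of $P$ on $JC$ and $JX$. So the symmetric bundle $\cO(D-\Delta)\otimes\mathcal N_X$ induces zero on $JX$, and has the form $\kappa\boxtimes\kappa$. Restricting to the diagonal we find $\chi(\kappa)=t/2$.

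Thus $D$ is the divisor of a section of $(\kappa\boxtimes\kappa)\otimes\mathcal N_X^{-1}(\Delta)$, which plays the role of a Szeg\H o kernel. Set $\cE=\rho_*\kappa$. Since $\Delta_X\leq(\rho\times\rho)^*\Delta_C$, this section gives
$$
S\in H^0\big(C\times C,(\cE\boxtimes\cE)\otimes\mathcal N^{-1}(\Delta)\big),
$$
symmetric up to sign. Near a general point of $\Delta$, in the basis given by the sheets of $\rho$, the diagonal entries of $S$ have simple poles and the other entries are regular. So $S|_\Delta$ is generically a non-degenerate symmetric tensor.

Fix a general $q\in C$ and let $M=\mathcal N|_{C\times\{q\}}(-q)$, of degree $mg-1$. The restriction of $S$ to $C\times\{q\}$ is a map $M^{\oplus k}\ra\cE$ which is invertible at $q$. Its determinant vanishes on an effective divisor $Z$ of degree
\begin{equation}\label{ell}
\ell=\chi(\cE)-k\chi(M)=\frac t2+k(h-mg).
\end{equation}
By Theorem \ref{genus}, $\ell\leq t/2+k(m-1)^2\leq t/2+(e-1)^2$.

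We have $\cE\subset M(Z)^{\oplus k}$. For a general projection $\lambda:\cE\ra M(Z)$, the section $(\lambda\boxtimes\lambda)(S)$ of $(M(Z)\boxtimes M(Z))\otimes\mathcal N^{-1}(\Delta)$ does not vanish identically on $\Delta$. Its divisor is symmetric, has degree $\ell$ and induces $1-N$ on $JC$. It meets $\Delta$ in $2\ell-2(h-mg)$ points, which is at most $2\ell+t$ because $\ell\geq0$ in \eqref{ell}. Removing fibre components only decreases these numbers.
\end{proof}

\section{The root system of a correspondence}

In this section and the next we prove the following statement, in which $P$ only needs to be simple.

\begin{thm}\label{roots}
Let $P\subset JC$ be a simple Prym-Tyurin variety of exponent $m$ and dimension $g$. Suppose that it is defined by a correspondence $D$ of degree $n\geq2$, without fibre components and with $t$ fixed points. There is a constant $c$ depending only on $m,n,t$ such that Theorem \ref{main}{\rm(iii)} holds if $g>c$.
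\end{thm}

From now on \emph{bounded} means bounded in terms of $m,n,t$. A priori the orbits of $D$ are infinite, so it is convenient to work with generic points. Let $\Omega$ be an algebraic closure of $\CC(z)$ and $\cG=\Aut(\Omega/\CC)$. For a smooth projective curve $T$ set $T^\circ=T(\Omega)\setminus T(\CC)$, the set of embeddings $\CC(T)\ra\Omega$. The group $\cG$ acts transitively on $T^\circ$. Divisors on $T\times T'$ without fibre components are the same as $\cG$-equivariant maps $\ZZ[T^\circ]\ra\ZZ[T'^\circ]$. Transposition is the adjoint for the scalar products $\langle\ ,\ \rangle$ in which the points are orthonormal. We set
$$
G:=\Delta-D,
$$
a symmetric operator on $\ZZ[C^\circ]$ which induces $N$ on $JC$.

\begin{lem}\label{cover}
There is a covering $\pi:C\ra Y_0$ of bounded degree, with $Y_0$ of bounded genus, such that $L:=\ker(\pi_*:\ZZ[C^\circ]\ra\ZZ[Y_0^\circ])$ is stable under $G$ and $G^2=mG$ on $L$.
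\end{lem}

\begin{proof}
The symmetric correspondence $\Gamma=G^2-mG$ induces zero on $JC$ and has degree $(n-1)(n+m-1)>0$. Fix $x_0\in C$. For general $x\in C$, the divisor $\Gamma(x)-\Gamma(x_0)$ is that of a non-constant function, of degree at most some bounded integer $d_0$.

Set $d_{i+1}=nd_0d_i$, and let $K_i\subset\CC(C)$ be the field generated by the functions of degree $\leq d_i$. As $[\CC(C):K_0]\leq d_0$, we have $K_i=K_{i+1}$ for some $i\leq d_0$. Define $\pi$ by $\CC(Y_0)=K_i$. This field is generated by at most $d_0$ functions $u_j$ of degree $\leq d_i$, so $Y_0$ has bounded genus.

For all constants $a_j$, the function
$$
x\longmapsto\prod_{x'\in D(x)}\Big(a_0+\sum_ja_ju_j(x')\Big)
$$
has degree at most $d_{i+1}$, so it belongs to $\CC(Y_0)$. By unique factorization of polynomials in the $a_j$, the cycle $\pi_*D(x)$ depends only on $\pi(x)$. Hence $DL\subset L$.

The divisor $\Gamma(x)-\Gamma(x_0)$ is a pull-back from $Y_0$. For general $x$ its two parts have disjoint images in $Y_0$, so $\Gamma(x)$ is itself a pull-back. By symmetry $\Gamma$ factors through $\pi_*$, and so it vanishes on $L$.
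\end{proof}

By the lemma, $(u,u'):=\langle u,Gu'\rangle$ is a positive definite form on
$$
W:=L_\QQ/\ker(G|_{L_\QQ}).
$$
Each $x\in C^\circ$ defines a linear form $\omega_x(u):=\langle x,Gu\rangle$ on $W$. The scalar product and the $\omega_x$ are integral on the image of $L$, and
\begin{equation}\label{frame}
\sum_{x\in C^\circ}\omega_x(u)^2=\langle Gu,Gu\rangle=m\,(u,u).
\end{equation}
We identify $y\in Y_0^\circ$ with its fibre in $C^\circ$. If $x\neq x'$ lie in the same fibre, then
\begin{equation}\label{diff}
(x-x',\,\cdot\,)=\omega_x-\omega_{x'},\qquad (x-x',x-x')=2+2\langle x,Dx'\rangle .
\end{equation}

Let $D_0=(\pi\times\pi)(D)\subset Y_0\times Y_0$. We call two fibres $y,y'$ \emph{adjacent} if $y=y'$ or $(y,y')\in D_0(\Omega)$. This defines a graph of bounded valence. If $u$ is supported on $y$ and $\omega_z(u)\neq0$, then $\pi(z)$ is adjacent to $y$.

Let $B_0\subset Y_0$ consist of the images of the fixed points of $D$, together with the branch points of the projections to $Y_0$ from the normalization of $D_0$. The components of $D_0$ have bounded bidegree, hence bounded genus by the Castelnuovo-Severi inequality. So $B_0$ has bounded cardinality.

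A place $v$ of $\Omega/\CC$ specializes each $y\in Y_0^\circ$ to a point $y(v)\in Y_0(\CC)$. Let $I_v(y)\subset\cG$ be the inertia group, consisting of the elements which fix $y$ and $v$. Suppose that
\begin{equation}\label{good}
y(v)\notin B_0,\qquad\sigma\in I_v(y).
\end{equation}
Then $\sigma$ fixes all fibres adjacent to $y$. For $x\in y$, the points $x$ and $\sigma x$ have the same specialization, which is not a fixed point of $D$. Hence $\langle x,D\sigma x\rangle=0$. By \eqref{diff}, if $\sigma x\neq x$ then
$$
\alpha=x-\sigma x\in W
$$
has norm $2$. Let $\Psi\subset W$ be the set of all vectors obtained in this way. It is stable under $\cG$. We divide $\Psi$ into \emph{components}, the classes of the equivalence relation generated by non-orthogonality. Since $x-\sigma^2x$ is zero or of norm $2$, we have $(\alpha,\sigma\alpha)<0$. In particular
\begin{equation}\label{keep}
\sigma\text{ preserves the component of }\alpha=x-\sigma x,\text{ and }\sigma\alpha\neq\alpha .
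\end{equation}

\begin{lem}\label{finite}
Each component of $\Psi$ generates an irreducible root lattice of bounded rank.
\end{lem}

\begin{proof}
Let $Q$ be the lattice generated by a component $\Psi_1$. It is an increasing union of irreducible root lattices of type $A$, $D$ or $E$. Suppose that its rank, possibly infinite, exceeds $8m+8$. Then there are orthonormal vectors $e_i$, $i\in I$, such that $Q$ consists of the finite integral combinations $\sum a_ie_i$ with $\sum a_i=0$ (type $A$), or with $\sum a_i$ even (type $D$). The isometries of $Q$ are signed permutations of the $e_i$.

Each $\omega_z|_Q$ is the scalar product with a unique integral vector $w_z$ having at most $4m$ non-zero coordinates. Indeed, $\omega_z(u)^2\leq m(u,u)$ by \eqref{frame}. In type $D$ this gives $\sum_i\omega_z(e_i)^2\leq m$, which also excludes half-integral coordinates. In type $A$, write $\omega_z(e_i-e_j)=b_i-b_j$ with integers $b_i$. On any finite subset of $I$, the squared distances of the $b_i$ from their mean add up to at most $m$. So all but at most $4m$ of the $b_i$ are equal, and we subtract their common value.

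Let $\alpha=x-\sigma x=\pm e_i\pm e_j$ belong to $\Psi_1$, with $\sigma$ as in \eqref{good}. By \eqref{keep}, $\sigma$ acts on $Q$ and permutes $I$. By uniqueness $w_{\sigma z}=\sigma w_z$ for all $z$. The vector $\alpha-(w_x-\sigma w_x)$ is orthogonal to $Q$ and has at most $8m+2$ non-zero coordinates, so it vanishes. The coordinates of $w_x-\sigma w_x$ have even sum along each $\sigma$-orbit in $I$. Hence $i$ and $j$ lie in the same orbit.

For a fibre $y$ let $I(y)\subset I$ be the union of the supports of the $w_z$, $z\in y$. We claim that $i\in I(y)$ implies $j\in I(y)$. This is clear if $\omega_z(\alpha)=0$ for all $z\in y$. Otherwise $y$ is adjacent to $\pi(x)$, so $\sigma$ fixes $y$ and preserves $I(y)$, and the claim follows again. The pairs $\{i,j\}$ coming from $\Psi_1$ form a connected graph on $I$. By \eqref{frame} some $I(y)$ is non-empty, and then $I=I(y)$ has at most $4m\deg\pi$ elements.
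\end{proof}

We call the $\QQ$-span $\Lambda$ of a component a \emph{block}. The blocks are mutually orthogonal and are permuted by $\cG$. Each carries an irreducible root system $R_\Lambda$, formed by the vectors of norm $2$ in the lattice generated by the component. The restriction $\omega_z|_\Lambda$ is the scalar product with a weight $w_{z,\Lambda}$ of $R_\Lambda$.

Say that $\Lambda$ \emph{meets} a fibre $y$ if $w_{z,\Lambda}\neq0$ for some $z\in y$. In that case $\Lambda$ contains an element of $\Psi$ supported on a fibre adjacent to $y$. So a fibre meets boundedly many blocks. Non-orthogonal elements of $\Psi$ are supported on adjacent fibres. Hence, by Lemma \ref{finite}, the fibres met by one block are within a bounded distance $\delta$ of each other.

Let $B_1\subset Y_0$ be the set of points joined to $B_0$ by at most $\delta$ steps of $D_0$. It has bounded cardinality. Suppose $y(v)\notin B_1$. By induction on the distance, every fibre $y'$ within distance $\delta$ of $y$ is fixed by $I_v(y)$ and has $y'(v)\notin B_0$.

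\begin{lem}\label{weyl}
Suppose that the block $\Lambda$ meets $y$ and that $y(v)\notin B_1$. Then every $\sigma\in I_v(y)$ preserves $\Lambda$ and acts on it by an element of $W(R_\Lambda)$.
\end{lem}

\begin{proof}
All the blocks $\sigma^j\Lambda$ meet $y$. Let $\Lambda^+$ be their sum. If $\omega_z|_{\Lambda^+}\neq0$, then $\pi(z)$ is within distance $\delta$ of $y$, and so
\begin{equation}\label{orbit}
z-\sigma^jz\in\Psi\cup\{0\}\quad\text{for all }j .
\end{equation}
If for one such $z$ the vector $z-\sigma z$ is non-zero and lies in $\Lambda^+$, then $\sigma\Lambda=\Lambda$ by \eqref{keep}. Otherwise all these vectors are orthogonal to $\Lambda^+$. Then every $\omega_z|_{\Lambda^+}$ is $\sigma$-invariant, and $\sigma$ is the identity on $\Lambda^+$ by \eqref{frame}. So $\sigma\Lambda=\Lambda$ in both cases.

Set $\Lambda'=(1-\sigma)\Lambda$ and $R'=R_\Lambda\cap\Lambda'$. The weights $w_{z,\Lambda}$ span $\Lambda$ by \eqref{frame}, so $R'$ spans $\Lambda'$ by \eqref{orbit}. Let $w\neq0$ be the orthogonal projection to $\Lambda'$ of one of these weights. It is a weight of $R'$. Let $\ell$ be the length of its $\sigma$-orbit. The orbit has sum zero, and by \eqref{orbit} it is a regular simplex whose edges are roots. Hence $(w,w)=1-1/\ell<1$.

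A non-zero weight of an irreducible root system of type $A$, $D$ or $E$ has norm at least $1/2$. Its norm is less than $1$ only in type $A_k$, and then it equals $k/(k+1)$. So $w$ lies in the span of a single component of $R'$, of type $A_{\ell-1}$. The roots $w-\sigma^jw$ are not orthogonal to $w$, so they lie in this component and span it. There $\sigma$ permutes the vertices of the simplex, so it acts as a product of reflections in edges. The vectors $w$ span $\Lambda'$, so this applies to every component of $R'$. As $\sigma$ is trivial on the orthogonal complement of $\Lambda'$ in $\Lambda$, it lies in $W(R')\subset W(R_\Lambda)$.
\end{proof}

\section{The Prym variety of the root system}

\begin{proof}[Proof of Theorem \ref{roots}]
Fix a fibre $y$, with stabilizer $\cG_y=\Gal(\Omega/\CC(Y_0))$. Let $\Lambda$ be a block which meets $y$, with stabilizer $\cG_\Lambda$, and set $R=R_\Lambda$.

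The points $z$ with $w_{z,\Lambda}\neq0$ form a finite set, preserved by $\cG_\Lambda$. Let $F\subset\Omega$ be the field that they generate. The group $\Gal(\Omega/F)$ acts trivially on $\Lambda$, and it is normal of finite index in $\cG_\Lambda$. Hence $\cG_\Lambda=\Gal(\Omega/\CC(Y))$ for a curve $Y$, and $Y^\circ$ is the $\cG$-orbit of $\Lambda$. The homomorphism $\cG_\Lambda\ra\Aut(R)$ gives a local system of weight lattices $\MM$ on an open subset of $Y$.

Let $T$ be the curve corresponding to $\cG_y\cap\cG_\Lambda$. A fibre meets boundedly many blocks and a block meets boundedly many fibres, so $T\ra Y_0$ and $T\ra Y$ have bounded degree. By Lemma \ref{weyl} the first map is unramified outside $B_1$. Hence $T$ and $Y$ have bounded genus, and $T\ra Y$ has boundedly many branch points. Let $B_2\subset Y$ consist of these branch points and the images of the points of $T$ over $B_1$. The inertia group at a point outside $B_2$ is a group $I_v(y)$ with $y(v)\notin B_1$. So the local monodromy there lies in $W(R)$.

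We now choose $\Lambda$. The genus of $C$ is at least $g$, so the number of branch points of $\pi$ tends to infinity with $g$. For each branch point outside $B_1$, choose $v$ specializing $y$ to it. Then $I_v(y)$ moves some $x\in y$. By \eqref{keep} it acts non-trivially on a block which meets $y$. There are boundedly many such blocks. So for one of them, the number $b$ of points of $Y$ with non-trivial local monodromy tends to infinity with $g$. The Euler characteristic formula gives
\begin{equation}\label{dim}
2\dim\Prym(Y,R)\geq b-2\rk R .
\end{equation}
Hence $\Prym(Y,R)\neq0$ once $g$ exceeds a bounded constant.

Let $\MM^\circ\subset W$ be the direct sum of the weight lattices of the blocks in the orbit $Y^\circ$. Consider the equivariant map
$$
\psi:\ZZ[C^\circ]\ra\MM^\circ,\qquad x\mapsto\sum_{\Lambda'\in Y^\circ}w_{x,\Lambda'} .
$$
Its adjoint over $\QQ$ is $\psi^\dagger(u)=Gu$. By Lemma \ref{cover},
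\begin{equation}\label{adj}
\psi\psi^\dagger=m,\qquad G\psi^\dagger=m\psi^\dagger .
\end{equation}
The map $\psi$ amounts to finitely many curves in $C\times Y$, each with a flat section of the pull-back of $\MM$ over an open subset. Pulling back cycles to these curves, multiplying by the sections and pushing forward, we obtain
$$
\psi:H_1(C,\ZZ)\ra H:=H_1(\Prym(Y,R),\ZZ).
$$
On a Galois covering of $Y$ which trivializes $\MM$, both $\psi$ and $\psi^\dagger$ become tuples of ordinary correspondences with rational coefficients. So they induce morphisms of rational Hodge structures, adjoint for the intersection forms, and \eqref{adj} holds in homology with $N$ in place of $G$.

Thus $\psi^\dagger$ embeds $H_\QQ\neq0$ in $H_1(P,\QQ)$. Since $P$ is simple, it is an isomorphism onto $H_1(P,\QQ)$. The self-adjoint operators $\psi^\dagger\psi$ and $N$ both have image $H_1(P,\QQ)$ and act on it by $m$, so they coincide. Let $f:C\ra P$ be the Abel-Prym map, so that $N=f^*f_*$. For $a,a'\in H_1(C,\ZZ)$ we get
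$$
\psi(a)\cdot\psi(a')=a\cdot Na'=\Xi(f_*a,f_*a').
$$
The map $f_*$ is onto $H_1(P,\ZZ)$ because $f^*$ is injective, and it has the same kernel as $\psi$. We obtain an isometric inclusion $H_1(P,\ZZ)\subset H$ of finite index. This is the required isogeny, and it remains to bound its degree.

Let $\LL\subset\MM$ be the local system of root lattices, and let $B\supset B_2$ contain the points with non-trivial local monodromy. The Weyl group acts trivially on $\MM/\LL$, so this local system extends to $Y\setminus B_2$. We obtain a homomorphism
$$
H_1(Y\setminus B,\MM)\ra H_1(Y\setminus B_2,\MM/\LL)
$$
to a finite group of bounded order. The scalar product on $\MM$ induces a pairing on $\MM/\LL$ with values in $\QQ/\ZZ$, so the intersection form modulo $\ZZ$ factors through this homomorphism. Hence $H$ has a subgroup of bounded index which pairs integrally with $H$, and in particular with $H_1(P,\ZZ)$. Since $\Xi$ is principal, this subgroup is contained in $H_1(P,\ZZ)$.
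\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{moduli}]
The variety $P$ is simple, since $\End(P)=\ZZ$. Proposition \ref{reduce} gives a curve $C$ and a correspondence on it whose exponent, degree $n$ and number of fixed points are bounded in terms of $e$ and $t$. If $n=0$, then $N=1$ and $(P,\Xi)=JC$. If $n=1$, the correspondence is the graph of an involution $\iota$, and $N=1-\iota$. Then $P$ is the Prym variety of $C\ra C/\iota$ and the induced polarization is $2\Xi$, so there are at most two branch points (\cite{mum}). If $n\geq2$ we apply Theorem \ref{roots}.

In case (iii) there are at most $2g+2c$ points with non-trivial local monodromy, by \eqref{dim}. The curve $Y$ with these points depends on at most $2g+5c$ parameters. For given $g$ there are finitely many choices for the root system, the monodromy and the isogeny. This proves the corollary for $g>c$, and the other values of $g$ are covered by enlarging $c'$.
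\end{proof}

We end with some examples. By the Lefschetz formula, a correspondence on $X$ with $t$ fixed points which defines $P$ has degree $g(X)-eg+t/2$. So if $t=0$, the variety $P$ is Hodge general and $X\ra P$ is birational onto its image, then this degree is at most $(e-1)^2$. For the Brill-Noether curves of a general curve of genus $7$ and $9$, the exponents are $5$ and $14$ and the degrees are $8$ and $43$ (\cite{o}). In this series the exponent grows exponentially with the genus.

The bound of Theorem \ref{genus} has the right order in every dimension $g\geq3$. Take a very general covering of $\PP^1$ of genus $g$ and degree $m+2$, and consider the curve of pairs $x+x'$ contained in a fibre. It has $m$ times the minimal class in the Jacobian, and the Riemann-Hurwitz formula shows that its genus is $mg+\binom m2$.

\begin{rem}
In Theorem \ref{genus}, the hypothesis on $A$ serves to make $d$ and $s$ integers, so that $s<0$ implies $s\leq-1$. We do not prove the conjecture of \cite{jsz} without it. A proof for all simple ppav would extend Theorem \ref{main} to all simple Prym-Tyurin varieties, with no change in the rest of the argument.
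\end{rem}

\begin{rem}
Lange and Pauly constructed Prym-Tyurin varieties of exponent $60$ and dimension $8(q-1)$ from \'etale $W(E_8)$-coverings of curves of genus $q$ (\cite{lp}). By the Lefschetz formula, the correspondences on their curves which define these varieties have a number of fixed points growing linearly with $q$. So Theorem \ref{main} does not apply to them. We do not know whether every simple Prym-Tyurin variety of fixed exponent and large dimension comes from a local system of lattices of bounded rank on some curve.
\end{rem}

\end{document}
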